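# Zero-cycles on varieties over $p$-adic fields and analytic Brauer groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We pair zero-cycles on a smooth proper variety over a $p$-adic field with the Brauer group of the associated rigid space. We determine the right kernel and the image of this pairing, with no assumption on integral models. For a surface, the pairing is perfect modulo divisible cycles if the components of the reduction satisfy the Tate conjecture. Perfectness for all surfaces is equivalent to the Tate conjecture for surfaces over finite fields, and it fails in dimension three.

## 1. Introduction

Fix a finite extension $k$ of $\mathbb Q_p$, with integer ring $\mathfrak o$ and residue field $\mathbb F$. For a smooth proper variety $X$ over $k$, evaluation at closed points defines Manin's pairing
$$\mathrm{CH}_0(X)\times \mathrm{Br}(X)\longrightarrow \mathbb Q/\mathbb Z. \tag{M}$$
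For curves, Lichtenbaum [L] showed that it identifies the degree-zero part $A_0(X)$ with the dual of $\mathrm{Br}(X)/\mathrm{Br}(k)$.

Suppose that $X$ has a regular proper flat model $\mathscr X$. Saito and Sato [SS2, Theorem 1.1.3], building on [CTS], proved that the right kernel of (M) is $\mathrm{Br}(\mathscr X)$, and that $A_0(X)$ surjects onto the dual of $\mathrm{Br}(X)/(\mathrm{Br}(k)+\mathrm{Br}(\mathscr X))$. Their purity hypothesis is now a theorem of Česnavičius [Ce].

The kernel of this surjection need not be divisible, even for a surface [PS, Example 8.2]. Extending a theorem of Saito [S], Esnault and Wittenberg [EW, Theorem 3.1] proved that it is $\ell$-divisible for a surface under three conditions: $\ell\ne p$, the Albanese variety has potentially good reduction, and the components of the special fiber satisfy the Tate conjecture. See [KR] for open surfaces. In this paper we remove the first two conditions by enlarging the Brauer group.

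### 1.1

Let $X^{\rm an}$ be the adic space of $X$, and put $\mathrm{Br}(X^{\rm an}):=H^2_{\text{ét}}(X^{\rm an},\mathbb G_m)$. Its torsion subgroup is $\mathrm{Br}(X)$, but it usually has elements of infinite order (cf. [Ge]). By §2.1, (M) extends to a pairing
$$\langle\ ,\ \rangle:\mathrm{CH}_0(X)\times \mathrm{Br}(X^{\rm an})\longrightarrow \mathbb Q/\mathbb Z. \tag{M$'$}$$

Call a discrete valuation $v$ of $K=k(X)$ *divisorial* if its ring dominates $\mathfrak o$ and its residue field $\kappa(v)$ has transcendence degree $\dim X$ over $\mathbb F$. It defines a point of $X^{\rm an}$ with completed residue field $K_v$. Let $\mathrm{Br}_{\rm ur}(X^{\rm an})$ consist of the classes whose image in $\mathrm{Br}(K_v)$ lies in $\mathrm{Br}(\mathscr O_{K_v})$ for every divisorial $v$. Put
$$B(X):=\mathrm{Br}(X^{\rm an})/(\mathrm{Br}(k)+\mathrm{Br}_{\rm ur}(X^{\rm an})).$$

**Theorem 1.1.1.** *Let $X$ be any smooth proper variety over $k$.*

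1. *The right kernel of (M′) is $\mathrm{Br}_{\rm ur}(X^{\rm an})$.*
2. *The map $\Phi:A_0(X)\to \mathrm{Hom}(B(X),\mathbb Q/\mathbb Z)$ is surjective.*

If a regular model $\mathscr X$ exists, purity gives $\mathrm{Br}(X)\cap\mathrm{Br}_{\rm ur}(X^{\rm an})=\mathrm{Br}(\mathscr X)$, and we recover the theorem of Saito and Sato. The proof of (1) relies on their local theorem.

### 1.2

Our main result determines the kernel of $\Phi$ for a surface. For divisorial $v$, let $Y_v$ be a smooth projective model of $\kappa(v)$. For a prime $\ell$, put
$$t_\ell(X):=\sum_v \operatorname{corank}\mathrm{Br}(Y_v)\{\ell\}.$$
Only the components of the special fiber of one regular model can contribute, since the other $Y_v$ are ruled. The Tate conjecture for $Y_v$ is equivalent to the finiteness of $\mathrm{Br}(Y_v)$, and to that of any one of its primary parts [Mi1].

**Theorem 1.2.1.** *Let $X$ be a smooth projective surface over $k$. Then $\mathrm{Ker}(\Phi)$ is the direct sum of a divisible group and a finite group. For every prime $\ell$, including $p$, the $\ell$-primary part of this finite group is generated by $t_\ell(X)$ elements. In particular, if the $Y_v$ satisfy the Tate conjecture, then*
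$$A_0(X)/A_0(X)_{\rm div}\ \xrightarrow{\ \sim\ }\ \mathrm{Hom}(B(X),\mathbb Q/\mathbb Z). \tag{L$'$}$$

When (L′) holds, the left kernel of (M) modulo its divisible part is dual to $\mathrm{Br}(X^{\rm an})/(\mathrm{Br}(X)+\mathrm{Br}_{\rm ur}(X^{\rm an}))$. Thus the cycles missed by $\mathrm{Br}(X)$ are detected by analytic classes of infinite order.

**Corollary 1.2.2.** *(L′) holds unconditionally for surfaces with $p_g=0$, for K3 surfaces with potentially good reduction, and for surfaces geometrically dominated by a product of curves. The last class includes all ruled, abelian, Kummer and Fermat surfaces, with arbitrary reduction.*

### 1.3

One would like (L′) for every variety. The following result shows that neither restriction in Theorem 1.2.1 is an artifact of the proof.

**Theorem 1.3.1.**

1. *(L′) holds for all smooth projective surfaces over all finite extensions of $\mathbb Q_p$ if and only if the Tate conjecture holds for all smooth projective surfaces over finite fields of characteristic $p$.*
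2. *For every $k$ and every $d\ge3$, (L′) fails for some smooth projective $k$-variety of dimension $d$.*

We do not prove the Tate conjecture. In dimension at least three, we also leave open whether $\mathrm{Ker}(\Phi)$ is finite modulo its divisible part.

### 1.4

After preliminaries in §2, we prove in §3 a Hartogs-type theorem, which glues one-forms given on curves. It implies that the Albanese kernel is divisible modulo torsion. Theorem 1.1.1 is proved in §4. In §5, Bloch's method reduces Theorem 1.2.1 to a statement on classes in $H^3(X,\mathbb Q_\ell(1))$ that vanish on all curves. Its $p$-part, proved in §6, combines the Hartogs theorem with $p$-adic Hodge theory. Theorem 1.3.1 is proved in §7.

Gluing data given on curves is a strategy of Wiesend, Drinfeld and Kerz–Saito (see [KS]). The blow-up and Bertini argument in §3.2 follows [SS1]. The use of divisible coefficients and weights follows Jannsen, [SS1] and [EW].

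## Notation

Varieties are geometrically integral. A curve $D\subset X$ is any reduced closed subscheme of dimension one, but a *smooth curve* is assumed geometrically connected. We write $T(X)$ for the kernel of the Albanese map on $A_0(X)$, and $\mathrm{Tr}$ for $\mathrm{Tr}_{k/\mathbb Q_p}$. For an abelian group $M$, we write $M^*=\mathrm{Hom}(M,\mathbb Q/\mathbb Z)$ and $M_{\mathbb Q}=M\otimes\mathbb Q$, and we denote by $M\{\ell\}$, $M_{\rm div}$ and $V_\ell M$ its $\ell$-primary torsion, its maximal divisible subgroup and its rational Tate module. Cohomology is étale, except that $|V|$ denotes the topological space of a rigid space $V$.

## 2. Preliminaries

### 2.1. Analytic Brauer classes

**Lemma 2.1.1.** *Let $V$ be the adic space of a proper $k$-scheme, and let $\rho:V_{\text{ét}}\to|V|$ be the projection.*

1. *The map $H^2(|V|,\mathscr O^\times)\to\mathrm{Br}(V)$ has torsion cokernel.*
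2. *If $\dim V\le1$, then $\mathrm{Br}(V)=H^0(|V|,R^2\rho_*\mathbb G_m)$, and this group is torsion.*
3. *Every class in $\mathrm{Br}(V)$ is torsion on a neighborhood of each point of the Berkovich space of $V$.*

*Proof.* We have $R^1\rho_*\mathbb G_m=0$. The higher direct images are torsion, since their stalks are Galois cohomology groups. This gives (1). It also gives (2), because the cohomological dimension of $|V|$ is at most $\dim V$ [dJP, §2.5].

For (3), let $\Sigma$ be the closure of a rank one point $y$. It is the intersection of the affinoid neighborhoods of $y$ in the Berkovich space, so it suffices to show $H^2(\Sigma,\mathscr O^\times)=0$. Let $I\subset\mathscr O|_\Sigma$ be defined by $|f(y)|<|p^2|$. Then $\mathscr O/I$ and $\mathscr O^\times/(1+I)$ are constant on the irreducible space $\Sigma$, hence acyclic. Since $\mathscr O$ is acyclic and $1+I\simeq I$, the assertion follows. ∎

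The Kummer sequence and GAGA identify $\mathrm{Br}(V)_{\rm tors}$ with the torsion of the algebraic Brauer group. So analytic and algebraic Brauer groups agree on proper curves, and (M′) is well defined. By (3) and compactness, each class defines a character of finite order.

The Kummer sequence also gives exact sequences
$$0\to \mathrm{Br}(X^{\rm an})/n\xrightarrow{\ \delta\ } H^3(X,\mu_n)\to H^3(X^{\rm an},\mathbb G_m)[n]\to0 .$$
Hence $E_\ell(X):=\varprojlim \mathrm{Br}(X^{\rm an})/\ell^m$ is a submodule of the finitely generated $\mathbb Z_\ell$-module $H^3(X,\mathbb Z_\ell(1))$, and the quotient is torsion-free.

### 2.2. Torsion cycles

Let $d=\dim X$, and let $z$ be a zero-cycle with $nz=\sum_C\mathrm{div}(g_C)$. The functions $g_C$ define a class $\zeta\in H^{2d-1}_D(X,\mu_n^{\otimes d})$, where $D=\bigcup C$.

**Lemma 2.2.1.** *For $\alpha\in\mathrm{Br}(X^{\rm an})$, we have $\langle z,\alpha\rangle=\pm\,\zeta\cup\delta\alpha$ in $H^{2d+2}(X,\mu_n^{\otimes d+1})=\frac1n\mathbb Z/\mathbb Z$.*

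*Proof.* By Lemma 2.1.1, $\alpha|_D$ comes from some $a\in H^2(D,\mu_m)$, and $\delta\alpha|_D$ is the Bockstein of $a$. Up to sign, the Bockstein of $\zeta$ in $H^{2d}_D(X,\mu_m^{\otimes d})$ is the cycle class of $z$ (cf. [CTSS, §1]). The two Bockstein maps are adjoint up to sign, and $\mathrm{cl}(z)\cup a=\langle z,\alpha\rangle$. ∎

Now let $d=2$. Let $N_\ell\subset H^3(X,\mathbb Q_\ell/\mathbb Z_\ell(2))$ consist of the classes supported on curves. By Bloch and Merkurjev–Suslin, $\zeta\mapsto z$ is a well-defined surjection
$$N_\ell\twoheadrightarrow \mathrm{CH}_0(X)\{\ell\} \tag{2.2.2}$$
(see [CTSS, §1]). Under Poincaré–Tate duality, $N_\ell$ is the annihilator of
$$\Xi_\ell(X):=\{\xi\in H^3(X,\mathbb Z_\ell(1)) : \xi|_D=0\text{ for every curve }D\subset X\}.$$

### 2.3. Semistable models

Let $\mathscr X$ be projective and strictly semistable of relative dimension two over $\mathfrak o$, with special fiber $Y=Y_1\cup\dots\cup Y_c$. Let $Y^{(j)}$ be the disjoint union of the $j$-fold intersections.

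We write $\mathfrak T_m(n)$ for $\mu_{\ell^m}^{\otimes n}$ if $\ell\ne p$, and for Sato's étale Tate twist [Sa] if $\ell=p$. These complexes have products and cycle classes with supports. There are perfect pairings [Sa, Theorem 10.1.1]
$$H^j(\mathscr X,\mathfrak T_m(n))\times H^{7-j}_Y(\mathscr X,\mathfrak T_m(3-n))\to\mathbb Z/\ell^m. \tag{2.3.1}$$
Moreover $\mathfrak T_m(1)=\mathbb G_m\otimes^{\mathbb L}\mathbb Z/\ell^m[-1]$. We use this formula to define $\mathbb Z_\ell(1)$-cohomology of formal schemes and of schemes over $\mathbb F$ as well.

Let $\widehat{\mathbb G}_m$ be the sheaf of units of the formal completion of $\mathscr X$, on $Y_{\text{ét}}$.

**Lemma 2.3.2.**

1. *$R\Gamma(\mathscr X,\mathfrak T_m(1))=R\Gamma(Y,\widehat{\mathbb G}_m\otimes^{\mathbb L}\mathbb Z/\ell^m)[-1]$.*
2. *The $j$-th cohomology group of $\mathrm{Ker}(\widehat{\mathbb G}_m\to\mathbb G_{m,Y})$ is isogenous to $H^j(\mathscr X,\mathscr O)$, and it vanishes for $j\ge3$.*
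3. *The map $H^3(Y,\widehat{\mathbb G}_m)\to\bigoplus_iH^3(Y_i,\mathbb G_m)$ is injective.*

*Proof.* For a $p$-torsion-free ring $R$ henselian along $p$, the $n$-th power map is a bijection from $1+p^2R$ to $1+np^2R$. So (1) follows from proper base change. For (2), the logarithm identifies $1+p^2\widehat{\mathscr O}$ with $\widehat{\mathscr O}$, and the remaining quotient is a finite extension of copies of $\mathscr O_Y$. For (3), use (2), the resolution
$$0\to\mathbb G_{m,Y}\to\mathbb G_{m,Y^{(1)}}\to\mathbb G_{m,Y^{(2)}}\to\mathbb G_{m,Y^{(3)}}\to0, \tag{2.3.3}$$
and the vanishing of $\mathrm{Br}(Y^{(2)})$ and $\mathrm{Pic}(Y^{(3)})$. ∎

## 3. Gluing one-forms given on curves

### 3.1. A Hartogs theorem

**Lemma 3.1.1.** *Let $f(x,y)$ be a $\mathbb Q_p$-valued function on $\mathbb Z_p^a\times\mathbb Z_p^b$ which is locally analytic in $x$ and in $y$ separately. Then $f$ is analytic on a non-empty open set.*

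*Proof.* Let $A_N$ be the set of $y$ for which the Mahler coefficients of $u\mapsto f(p^Nu,y)$ satisfy $|c_\mu(y)|\le p^{N-4|\mu|}$ for all $\mu$. These sets are closed and cover $\mathbb Z_p^b$, so one of them contains a ball. For $y$ in that ball, $f(p^Nu,y)$ is a power series whose coefficient of $u^\mu$ is bounded by $p^{N-3|\mu|}$. This bound persists on smaller balls.

Repeat the argument in the other variable and rescale. The double Mahler coefficients then satisfy $|c_{\mu\nu}|\le p^{-3\max(|\mu|,|\nu|)}$. Since $|\mu!\,\nu!|\ge p^{-|\mu|-|\nu|}$, the Mahler series is a convergent power series. It equals $f$ by separate continuity. ∎

Let $X$ be a smooth projective surface and $\mathscr T$ an $\Omega^1_X$-torsor. For a smooth curve $C\subset X$, let $\mathscr T_C$ be the induced $\Omega^1_C$-torsor.

**Proposition 3.1.2.** *Let $B\subset X(k)$ be open and non-empty, let $\sigma_B$ be a $k$-analytic section of $\mathscr T$ on $B$, and let $f:B\to\mathbb Q_p$ be a function. Suppose that, for every smooth curve $C\subset X$ meeting $B$, there is a global section $\sigma_C$ of $\mathscr T_C$ such that $f|_{B\cap C(k)}$ is locally $\mathbb Q_p$-analytic with differential $\mathrm{Tr}(\sigma_C-\sigma_B)$.*

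*Then $\mathscr T$ has a global section $\sigma$ such that, near some point $o\in B$, we have $\sigma-\sigma_B=dF$ and $f=\mathrm{Tr}\,F$ for a $k$-analytic function $F$.*

*Proof.* Two general pencils of hyperplane sections give local coordinates whose level sets are smooth curves. By Lemma 3.1.1, $f$ is $\mathbb Q_p$-analytic near some $o\in B$.

Choose a general pencil through $o$, written as $C_\lambda:y=\lambda x$ for local coordinates $x,y\in K=k(X)$ at $o$. Expand $f$ in the variables $x_\tau=\tau(x)$ and $y_\tau=\tau(y)$, where $\tau$ runs over the embeddings $k\to\overline{\mathbb Q}_p$. For almost all $\lambda\in k$, the substitution $y_\tau=\tau(\lambda)x_\tau$ leaves no monomial involving two different embeddings. The tuples $(\tau\lambda)_\tau$ are Zariski dense, so $f$ itself has no such monomial. By Galois invariance, $f=\mathrm{Tr}\,F$ with $F$ $k$-analytic near $o$. Put $\sigma=\sigma_B+dF$. Near $o$, it restricts to $\sigma_C$ on every smooth curve through $o$.

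We show that $\sigma$ is rational. Take an algebraic section $\sigma_0$ of $\mathscr T$ with polar divisor $Z\not\ni o$. Write $\sigma-\sigma_0=a\,dx+b\,dy$, and put $g=xa+yb$. For almost all $\lambda\in k$, the germ $g(x,\lambda x)\,dx/x$ belongs to $H^0(C_\lambda,\Omega^1(Z))$.

Choose $g_1,\dots,g_m\in K$ such that the $g_j\,dx/x$ form a basis of this space for the generic member of the pencil. Expand $g$ and the $g_j$ in $k(\lambda)((x))$. Each maximal minor of their coefficient matrix vanishes for almost all $\lambda\in k$, hence identically. Therefore $g\in\sum_j k(y/x)g_j\subset K$.

So the contraction of $\sigma-\sigma_0$ with the vector field $x\partial_x+y\partial_y$ is rational. A second pencil through $o$ gives an independent vector field with the same property. Hence $\sigma$ is rational.

Finally, suppose that $\sigma$ has a pole along a divisor. Take a smooth curve $C$ through $o$ and through a general point of that divisor, with general tangent direction there. Then $\sigma|_C=\sigma_C$ has a pole, a contradiction. ∎

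### 3.2. Characters of one-cycles

Let $\mathscr X$ be a regular projective flat model of a surface $X$ with $X(k)\neq\emptyset$, and let $Y_1,\dots,Y_c$ be the components of its special fiber. Fix a base point for the Albanese map. For $\omega\in H^0(X,\Omega^1)$, let $\chi_\omega$ be the composite
$$\mathrm{CH}_1(\mathscr X)\to\mathrm{CH}_0(X)\to\mathrm{Alb}_X(k)\xrightarrow{\ \mathrm{Tr}\circ\log_\omega\ }\mathbb Q_p .$$

**Proposition 3.2.1.** *Every homomorphism $\chi:\mathrm{CH}_1(\mathscr X)\to\mathbb Z_\ell$ has the form $\chi(z)=z\cdot A+\chi_\omega(z)$ with $A\in\bigoplus_i\mathbb Q_\ell Y_i$. The second term is absent if $\ell\ne p$.*

*Proof.* For a smooth curve $C\subset X$ with a rational point, take a regular proper model $\mathscr C\to\mathscr X$. The group $\mathrm{Pic}^0(\mathscr C)$ of line bundles of degree zero on all vertical curves is an open subgroup of $J_C(k)$. If $\ell\neq p$, then $\chi$ kills it. If $\ell=p$, then $\chi$ is given on it by $\mathrm{Tr}\circ\log_{\omega_C}$ for some $\omega_C\in H^0(C,\Omega^1)$.

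In the latter case, apply Proposition 3.1.2 to the trivial torsor and the function $f(x)=\chi(\overline{\{x\}})$. We obtain a form $\omega$ and a point $o$ such that $f$ becomes constant near $o$ once $\chi_\omega$ is subtracted from $\chi$. So in both cases we may assume that, for some $o\in X(k)$:

(∗) $\chi$ kills $\mathrm{Pic}^0(\mathscr C)$ for every smooth curve $C$ through $o$.

Call an integral horizontal curve on $\mathscr X$ *good* if it is regular and is either equal to or disjoint from the closure $\bar o$.

*Claim. Let $z$ be a combination of pairwise disjoint good curves with $z\cdot Y_i=0$ for all $i$. Then $\chi(z)=0$.*

Let $Z$ be the union of these curves and $\bar o$. In large degree, every form over $\mathbb F$ vanishing on $Z\otimes\mathbb F$ lifts to a form vanishing on $Z$. Regularity of the resulting hypersurface section at the closed points of $Z$ depends only on the reduction of the form, and is a condition of positive density. By [CP, §1.1], the forms cutting each $Y_i$ in an irreducible curve have density one.

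Choose a form with both properties, and a lift whose zero scheme $\mathscr C_0\subset\mathscr X$ has smooth generic fiber. Then $z$ is a Cartier divisor on $\mathscr C_0$, of degree zero on each vertical curve $\mathscr C_0\cap Y_i$. On a desingularization of $\mathscr C_0$ it lies in $\mathrm{Pic}^0$, so (∗) proves the claim.

Through a general closed point of $Y_i$ there is a good curve $w_i$ meeting no other component. By the claim, $a_i=\chi(w_i)/(w_i\cdot Y_i)$ is independent of $w_i$. Put $A=\sum a_iY_i$. The claim also shows that $\chi(z)=z\cdot A$ for every good curve $z$.

Let $b$ be the blow-up of a closed point $y\in\mathscr X$. Then $\chi\circ b_*$ satisfies (∗), and so defines a divisor $A_1$ in the same way. Some good curve passes through $y$. Testing on its strict transform and on those of the $w_i$ gives $A_1=b^*A$. Every horizontal curve becomes good after finitely many such blow-ups, so $\chi(z)=z\cdot A$ for all horizontal $z$.

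Finally, a multiple of any vertical curve is rationally equivalent to a horizontal cycle. To see this, move it on a desingularization of a horizontal surface containing it. ∎

**Corollary 3.2.2.** *For every smooth proper variety $X$ over $k$, we have $T(X)\otimes\mathbb Q/\mathbb Z=0$.*

*Proof.* Suppose first that $X$ is as in Proposition 3.2.1. Write a homomorphism $\mathrm{CH}_0(X)\to\mathbb Z_\ell$ as $z\cdot A+\chi_\omega(z)$. The first term has finitely generated torsion-free image. It therefore kills $A_0(X)$, which is generated by images of open subgroups of groups $J_C(k)$. So the homomorphism kills $T(X)$.

By duality, $T(X)\otimes\mathbb Q_\ell/\mathbb Z_\ell$ maps to zero in $\mathrm{CH}_0(X)\otimes\mathbb Q_\ell/\mathbb Z_\ell$. It is thus a quotient of the finite group $(\mathrm{CH}_0(X)/T(X))\{\ell\}$. Being divisible, it vanishes.

A semistable alteration and a norm argument give the case of any surface. In higher dimension, we may assume $X$ projective by birational invariance. Every zero-cycle then lies on a smooth complete intersection surface with the same Albanese variety. ∎

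## 4. Proof of Theorem 1.1.1

### 4.1. The right kernel

By Lemma 2.1.1, a class in $\mathrm{Br}(X^{\rm an})$ comes locally from $H^2(V,\mu_n)$. We may take $V$ to be the generic fiber of the completion of an affine open $\mathrm{Spec}\,R$ of a model. By [Hu, Theorem 3.2.1], we have $H^2(V,\mu_n)=H^2(R^h[1/p],\mu_n)$, where $R^h$ is the henselization along $p$. After passing to an étale neighborhood of the special fiber, it suffices to prove the following.

**Lemma 4.1.1.** *Let $\mathscr U$ be flat of finite type over $\mathfrak o$, with smooth generic fiber $U$. A class $a\in\mathrm{Br}(U)$ vanishes at all closed points whose closure is finite over $\mathfrak o$ if and only if it is unramified at all divisorial valuations centered on $\mathscr U$.*

*Proof.* Assume that $a$ vanishes at these points. A divisorial $v$ is the generic point of the reduced special fiber $Y'$ of a regular scheme $\mathscr U'$ birational over $\mathscr U$, and we may take $Y'$ smooth.

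We use the local theorem [SS2, Corollary 3.2.3], together with purity. It says that if $R$ is the henselization of a regular model at a closed point, and the components of the special fiber are regular there, then a class in $\mathrm{Br}(R[1/p])$ vanishing at all closed points is zero.

Apply this at each closed point of $Y'$. It follows that $a$ is split by the maximal unramified extension at $v$, and that its residue in $H^1(\kappa(v),\mathbb Q/\mathbb Z)$ splits at every closed point of $Y'$. The residue vanishes by the Chebotarev theorem.

Conversely, unramifiedness is preserved by finite extensions $L/k$. By Néron smoothening [BLR, §3.1], each point of $\mathscr U(\mathfrak o_L)$ lifts to a smooth $\mathfrak o_L$-model of $U_L$. The class $a$ extends to that model by [Ce]. So its value lies in $\mathrm{Br}(\mathfrak o_L)=0$. ∎

### 4.2. Surjectivity

A class that kills $A_0(X)$ gives the same character as a constant class. So §4.1 embeds $B(X)$ in the torsion subgroup of $A_0(X)^*$. We have $A_0(X)/\ell=0$ for almost all $\ell$ ([SS1]; see [CT2, Théorème 3.25]). Hence $B(X)\{\ell\}=0$ for almost all $\ell$.

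We show that each $B(X)[\ell]$ is finite. The group $A_0(X)/T(X)$ is open in $\mathrm{Alb}_X(k)$, so its dual has finite $\ell$-torsion. It remains to bound the image of $B(X)\{\ell\}$ in $T(X)^*$. By Corollary 3.2.2, this image injects into $T(X)\{\ell\}^*$. By Lemma 2.2.1, it lies there in a quotient of the finitely generated $\mathbb Z_\ell$-module $E_\ell(X)$. Being torsion, it is finite.

Thus $B(X)^*$ is a finite product of finitely generated $\mathbb Z_\ell$-modules, and it satisfies the ascending chain condition on closed subgroups. For a smooth projective curve $C\to X$, the group $A_0(C)$ is compact and its subgroups of finite index are open. So its image in $B(X)^*$ is closed. These images generate the dense subgroup $\mathrm{Im}(\Phi)$, and finitely many of them suffice. Hence $\mathrm{Im}(\Phi)$ is closed, and $\Phi$ is surjective. ∎

## 5. Proof of Theorem 1.2.1

### 5.1. The key proposition

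Let $X$ be a smooth projective surface. Write $\Xi=\Xi_\ell(X)$ and $E=E_\ell(X)$.

**Proposition 5.1.1.** *The $\mathbb Z_\ell$-module $(\Xi+E)/E$ has rank at most $t_\ell(X)$.*

We first deduce the theorem. By Corollary 3.2.2, $T(X)/T(X)_{\rm tors}$ is divisible. By (2.2.2), each $T(X)\{\ell\}$ is of cofinite type, and by §4.2 it is divisible for almost all $\ell$. Hence $T(X)$ is the sum of a divisible group and a finite group, as predicted in [CT1].

Classes from $H^1(k,\mathrm{Pic}^0_X)$ pair with $A_0(X)$ through Tate duality for $\mathrm{Alb}_X$. So $T(X)_{\rm div}\subset\mathrm{Ker}(\Phi)\subset T(X)$, which proves the first assertion.

By Lemma 2.2.1 and (2.2.2), $\mathrm{Ker}(\Phi)\{\ell\}$ is a quotient of $N_\ell\cap E^\perp=(\Xi+E)^\perp$. Modulo its divisible part, this last group is dual to the torsion subgroup of $H^3(X,\mathbb Z_\ell(1))/(\Xi+E)$. Since $H^3(X,\mathbb Z_\ell(1))/E$ is free, that torsion subgroup is generated by $t_\ell(X)$ elements. This proves Theorem 1.2.1, admitting the proposition.

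### 5.2. The semistable case

Let $\mathscr X$ be as in §2.3, with generic fiber $X$. Assume that $X(k)\ne\emptyset$ and that the connected components of each $Y^{(j)}$ are geometrically connected. Put $P=H^3(\mathscr X,\mathbb Q_\ell(1))$, and let $M$ be its image in $H^3(X,\mathbb Q_\ell(1))$.

**Lemma 5.2.1.** *We have $\Xi_{\mathbb Q}\subset M$.*

Suppose $\ell\neq p$. Then $H^4_Y(\mathscr X,\mathbb Q_\ell(1))$ is dual to $H^3(Y,\mathbb Q_\ell(2))$, which vanishes by weights. So $M$ is the whole of $H^3(X,\mathbb Q_\ell(1))$. The case $\ell=p$ is proved in §6.

Duality on the $Y_i$ (see [Mi2] for $\ell=p$) gives a map
$$u:P\to\bigoplus_iH^3(Y_i,\mathbb Q_\ell(1))=\bigoplus_iH^2(Y_i,\mathbb Q_\ell(1))^\vee.$$
Let $P^0\subset P$ consist of the classes whose image annihilates $\bigoplus\mathrm{Pic}(Y_i)$. Then $u(P^0)\subset\bigoplus(V_\ell\mathrm{Br}(Y_i))^\vee$.

**Lemma 5.2.2.** *The image of $P^0$ contains $\Xi_{\mathbb Q}$. The image of $\mathrm{Ker}(u)$ is contained in $E_{\mathbb Q}$.*

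*Proof.* Let $\xi\in\Xi$. By Lemma 5.2.1, after scaling, it lifts to $\tilde\xi\in H^3(\mathscr X,\mathbb Z_\ell(1))$. Let $\nu$ be the linear form that $u(\tilde\xi)$ induces on $\bigoplus\mathrm{Pic}(Y_i)$. By the projection formula, $\nu(\gamma)=\pm\tilde\xi\cup\mathrm{cl}_Y(\gamma)$ under (2.3.1).

Suppose that $\gamma\cdot Y_j=0$ for all $j$. By Proposition 3.2.1, every homomorphism $\mathrm{CH}_1(\mathscr X)\to\mathbb Z_\ell$ kills $\gamma$. So for each $m$ there is an $a$ with $\ell^a\gamma\in\ell^{a+m}\mathrm{CH}_1(\mathscr X)$. This relation holds on some divisor $\mathscr D\supset Y$, whose generic fiber is a curve $D$.

Therefore $\ell^a\mathrm{cl}_Y(\gamma)$ vanishes in $H^4_{\mathscr D}(\mathscr X,\mathfrak T_{a+m}(2))$. It is thus the boundary of a class $\zeta\in H^3_D(X,\mu_{\ell^{a+m}}^{\otimes2})$. Since $\xi|_D=0$, we have $\xi\cup\zeta=0$, and so $\ell^a\nu(\gamma)\equiv0 \pmod{\ell^{a+m}}$. As $m$ is arbitrary, $\nu(\gamma)=0$.

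Consequently $\nu(\gamma)=\gamma\cdot A$ for a vertical $\mathbb Q_\ell$-divisor $A$. Let $\psi$ be a generator of $H^1(\mathbb F,\mathbb Z_\ell)$. The class $\psi\cup c_1(\mathscr O(A))$ vanishes on $X$, and its linear form is a non-zero multiple of $\gamma\mapsto\gamma\cdot A$. Subtracting a multiple of it from $\tilde\xi$ gives a lift in $P^0$.

For the second assertion, Lemma 2.3.2(1) gives an exact sequence
$$0\to\big(\varprojlim H^2(Y,\widehat{\mathbb G}_m)/\ell^m\big)_{\mathbb Q}\to P\to V_\ell H^3(Y,\widehat{\mathbb G}_m)\to0 .$$
By Lemma 2.3.2(3), $\mathrm{Ker}(u)$ lies in the left-hand term. The natural map $H^2(Y,\widehat{\mathbb G}_m)\to\mathrm{Br}(X^{\rm an})$ sends that term into $E_{\mathbb Q}$. ∎

### 5.3. Proof of Proposition 5.1.1

We use the equivariant alteration theorem of de Jong and Vidal ([Vi, Proposition 4.4.1]; see [Zh, Lemme 3.8]). It provides a projective strictly semistable scheme $\mathscr X'$ over the integers of a finite extension $k'$, with an action of a finite group $G$. It also provides a $G$-invariant morphism $f:X'\to X$ from the generic fiber, with $k'(X')^G=k(X)$. After an unramified extension, §5.2 applies to $\mathscr X'$.

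We have $f^*\Xi\subset\Xi_\ell(X')^G$, so every element of $f^*\Xi_{\mathbb Q}$ lifts to $(P^0)^G$. Each $G$-orbit of components $Y_i'$ induces a divisorial valuation $v$ of $k(X)$, and distinct orbits induce distinct valuations. If $G_i$ is the stabilizer of $Y_i'$, then the field of $G_i$-invariant rational functions on $Y_i'$ is purely inseparable over $\kappa(v)$. Restriction and corestriction therefore give
$$\dim\big(\textstyle\bigoplus_iV_\ell\mathrm{Br}(Y'_i)\big)^G\le t_\ell(X).$$
By Lemma 5.2.2, $f^*$ maps a subspace of $\Xi_{\mathbb Q}$ of codimension at most $t_\ell(X)$ into $E_\ell(X')_{\mathbb Q}$. Since $f_*f^*=\deg f$, it remains to show that $f_*E_\ell(X')_{\mathbb Q}\subset E_{\mathbb Q}$.

Let $X'\xrightarrow{g}X''\xrightarrow{h}X$ be the Stein factorization. Then $h$ is finite and flat. The map $g$ is an isomorphism outside finitely many closed points of $X''$, and its fibers have dimension at most one. On the underlying spaces of the analytifications, we thus have $g_*\mathscr O^\times=\mathscr O^\times$ and $R^2g_*\mathscr O^\times=0$, while $R^1g_*\mathscr O^\times$ has finite support. By the Leray spectral sequence and Lemma 2.1.1(1), every class in $\mathrm{Br}(X'^{\rm an})$ has a non-zero multiple of the form $g^*\alpha$.

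The equality $f_*\delta(g^*\alpha)=\delta(\mathrm{Norm}_h\,\alpha)$ holds outside a finite subset of $X$. It holds on $X$ by purity, since $H^3$ with finite supports vanishes. This completes the proof. ∎

### 5.4. Proof of Corollary 1.2.2

For $p_g=0$, the Tate conjecture for the components is recorded in [EW, §§1 and 3]. In the other cases, note that the Tate conjecture descends along finite extensions of function fields. So we may extend $k$ and replace $X$ by a surface dominating it.

For K3 surfaces with good reduction, use [MP] and [KMP]. A product of two regular semistable curves becomes regular after blowing up its ordinary double points. The components of the special fiber are then birational to products of curves or to quadrics, and these satisfy the Tate conjecture. ∎

## 6. Proof of Lemma 5.2.1 for $\ell=p$

### 6.1. The dual exponential

Let $\vartheta\in H^1(k,\mathbb Z_p)$ be the logarithm of the cyclotomic character. For a smooth rigid space $V$, the results of [Sch, Corollary 6.13, Proposition 6.16] show that $1$ and $\vartheta$ induce functorial isomorphisms
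$$R\Gamma(V,\mathscr O)\oplus R\Gamma(V,\mathscr O)[-1]\simeq R\Gamma(V_{\text{proét}},\widehat{\mathscr O}), \tag{6.1.1}$$
$$R\Gamma(V,\Omega^{\ge1})\oplus R\Gamma(V,\Omega^{\ge1})[-1]\simeq R\Gamma(V_{\text{proét}},\mathrm{Fil}^1\mathbb B_{\rm dR}). \tag{6.1.2}$$
Composing $\mathbb Z_p(1)\to\mathrm{Fil}^1\mathbb B_{\rm dR}$ with the second projection gives a natural transformation
$$e:R\Gamma(V,\mathbb Z_p(1))\to R\Gamma(V,\Omega^{\ge1})[-1].$$
The Kummer class $\kappa(g)$ of a unit maps to $\pm d\log g$ in the first summand of (6.1.2). Hence $e(\kappa(g)\cup\vartheta)=\pm d\log g$.

Let $\mathbb D$ be the closed unit disc.

**Lemma 6.1.3.** *For a suitable choice of the sign of $e$, the following hold.*

1. *For $\beta\in H^2(\mathbb D,\mathbb Z_p(1))$, the function $x\mapsto\mathrm{inv}\,\beta(x)$ on $\mathbb D(k)$ is $\mathbb Q_p$-analytic near $0$, with differential $\mathrm{Tr}\,e(\beta)$.*
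2. *Every class in $H^3(\mathbb D^2,\mathbb Z_p(1))$ becomes torsion on a smaller polydisc.*

*Proof.* Let $S$ be $\mathrm{Spa}\,k$ or $\mathbb D$, and let $\mathrm{pr}:S\times\mathbb D\to S$ be the projection. Let $\mathscr U$ be the sheaf on $S_{\text{ét}}$ of units on the relative disc that equal $1$ on the zero section. Over a complete algebraically closed field, a closed disc has trivial Picard group and no cohomology in degrees at least two. Looking at stalks, we get
$$R\mathrm{pr}_*\mu_{p^m}=\mu_{p^m}\oplus(\mathscr U/p^m)[-1].$$

Let $\mathbb D'$ be the disc of radius $|p^2|$, with normalized coordinate $T$. Restriction to $S\times\mathbb D'$ sends $\mathscr U$ into $1+p^2T\mathscr O^+\langle T\rangle$, which the logarithm identifies with $T\mathscr O^+\langle T\rangle$. So on the second summand, restriction factors through the $p$-completion of $\bigoplus_{n\ge1}R\Gamma(S_{\text{proét}},\widehat{\mathscr O}^+)[-1]$.

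Take $S=\mathrm{Spa}\,k$. By Tate's theorem, $1$ and $\vartheta$ generate the cohomology of $\widehat{\mathscr O}^+$ up to bounded torsion. So rationally $\beta|_{\mathbb D'}=\kappa(\exp F)\cup\vartheta$ for some $F\in\mathscr O(\mathbb D')$. Here $\kappa(\exp F)$ means $p^{-N}\kappa(\exp p^NF)$ for large $N$, and the constant term of $F$ accounts for $H^2(k,\mathbb Q_p(1))$. Then $e(\beta)=\pm dF$, and local class field theory gives $\mathrm{inv}\,\beta(x)=\pm\mathrm{Tr}\,F(x)$. Both signs are universal, which proves (1).

For either $S$ and for $j\ge2$, the group $H^j(S_{\text{proét}},\widehat{\mathscr O}^+)$ is torsion by (6.1.1). It is derived $p$-complete, hence of bounded exponent. Applying the factorization first with $S=\mathbb D$ and then with $S=\mathrm{Spa}\,k$ proves (2). ∎

### 6.2. Vanishing of the dual exponential

Let $W$ be the kernel of $e:H^3(X,\mathbb Q_p(1))\to H^2(X,\Omega^{\ge1})$.

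**Lemma 6.2.1.** *Both $\Xi_{\mathbb Q}$ and $M$ are contained in $W$.*

*Proof.* We regard $R\Gamma$ as a functor to the derived $\infty$-category, and fix a cocycle $\xi$ of degree three. A *trivialization* over $Z\to X^{\rm an}$ is a homotopy class of null-homotopies of $\xi|_Z$. If trivializations exist, they form a torsor under $H^2(Z,\mathbb Z_p(1))$. We use the same term with rational coefficients.

The cocycle $e(\xi)$ is an $\Omega^1$-torsor $\mathscr T$, algebraic by GAGA, together with a curvature map $\mathscr T\to\Omega^2$ compatible with $d$. For smooth $Z$, the map $e$ sends a trivialization to a section of curvature zero of the induced torsor. We must find such a section on $X$.

Let $\xi\in\Xi$. The trivializations over a curve $D$ form a non-empty compact set. So we can choose trivializations $s_D$ for all $D$, compatibly with inclusions. They induce trivializations $s_x$ at all points $x\in X(k)$. By Lemma 6.1.3(2), there is also a rational trivialization $s_B$ over a small polydisc $B\subset X^{\rm an}$. For smooth $C$ and for $x\in B(k)$, put
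$$\sigma_C=e(s_C),\qquad \sigma_B=e(s_B),\qquad f(x)=\mathrm{inv}(s_x-s_B).$$
Apply Lemma 6.1.3(1) to $s_C-s_B$ on small discs in $C\cap B$. This verifies the hypothesis of Proposition 3.1.2. We obtain a global section $\sigma$ with $\sigma-\sigma_B$ exact near one point. Its curvature is a global two-form that vanishes near that point, hence everywhere. So $e(\xi)=0$.

Now let $\xi$ come from $\mathscr X$. An affine scheme of characteristic $p$ has $p$-cohomological dimension at most one. So the complex of Lemma 2.3.2(1) has no third cohomology on affine formal open subschemes, even in the limit over $m$. Choose trivializations on an affine formal cover.

On overlaps they differ by classes that vanish at all classical points, since $H^2(\mathfrak o_L,\mathbb Z_p(1))=0$ for every finite extension $L/k$. By Lemma 6.1.3(1), applied to small discs over these fields, $e$ kills the differences. Hence the local sections of curvature zero glue. ∎

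### 6.3. A dimension count

It remains to prove $\dim M\ge\dim W$. Put $r=[k:\mathbb Q_p]$, $q=\dim H^1(X,\mathscr O)$, $V=H^2(\overline X,\mathbb Q_p(1))$ and $h^0=\dim V^{G_k}$. Let $\tau$ be the dimension of the kernel of the Gysin map
$$\mathbb Q^{\pi_0(Y^{(2)})}\to\mathrm{NS}(Y^{(1)})_{\mathbb Q}.$$
We show that
$$\dim W\le rp_g+h^0+\tau\le\dim M .$$

*The first inequality.* The Tate module of an abelian variety over $k$ has no invariants. So $H^1(\overline X,\mathbb Q_p(1))$ has vanishing $H^0$ and $H^2$ over $k$, and there is an exact sequence
$$0\to H^1(k,V)\to H^3(X,\mathbb Q_p(1))\to H^3(\overline X,\mathbb Q_p(1))^{G_k}.$$

Let $\xi\in W\cap H^1(k,V)$. Its second component in (6.1.2) vanishes by definition. Its first component vanishes because $H^3(X,\Omega^{\ge1})$ injects into $H^3(\overline X,\mathbb Q_p(1))\otimes B_{\rm dR}^+$. By the comparison theorem [Sch, Theorems 8.4 and 8.8] and the Leray spectral sequence, $\xi$ dies in $H^1(k,V\otimes B^+_{\rm dR})$. Thus $\xi\in H^1_g(k,V)$.

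By [BK, §3], we have $\dim H^1_f(k,V)=rp_g+h^0$, and $H^1_g/H^1_f$ is dual to $D_{\rm cris}(V^\vee(1))/(1-\varphi)$. By [Ts], $D_{\rm cris}(V^\vee(1))$ is the kernel of monodromy on the second log crystalline cohomology of $Y$, with Frobenius divided by $p^2$. The monodromy-weight theorem for surfaces [Mo] shows that this kernel has no part of weight four. Hence $H^1_g=H^1_f$.

Again by [Ts], $\dim H^3(\overline X,\mathbb Q_p(1))^{G_k}$ is at most the dimension of the weight two part of the third log crystalline cohomology. By the weight spectral sequence [Mo], that part is a quotient of
$$\mathrm{Coker}\big(H^2_{\rm cris}(Y^{(1)})\to H^2_{\rm cris}(Y^{(2)})\big)_{\mathbb Q}.$$
This cokernel has dimension $\tau$ by duality. The first inequality follows.

*The second inequality.* Write $h^j(-)$ for $\dim H^j(-,\mathbb Q_p(1))$. Points over $\mathbb F$ have no such cohomology. For smooth projective curves and surfaces over $\mathbb F$, we have $h^0=h^1=0$ and $h^2=h^3$ [Mi2]. So (2.3.3) gives $h^1(Y)=0$ and
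$$h^3(Y)-h^2(Y)=\dim\mathrm{Coker}\big(H^3(Y^{(1)},\mathbb Q_p(1))\to H^3(Y^{(2)},\mathbb Q_p(1))\big)=\tau .$$
Omitting the coefficients $\mathbb Q_p(1)$, Lemma 2.3.2 gives an exact sequence
$$0\to H^1(X,\mathscr O)\to H^2(\mathscr X)\to H^2(Y)\to H^2(X,\mathscr O)\to H^3(\mathscr X)\to H^3(Y)\to0 .$$
Hence $h^3(\mathscr X)-h^2(\mathscr X)=r(p_g-q)+\tau$. The local Euler characteristic formula gives $h^2(X)=1+2rq+h^0$.

The cycle map $\mathrm{CH}_1(\mathscr X)/p^m\to H^4(\mathscr X,\mathfrak T_m(2))$ is surjective by [SS2, Theorem 1.3.1]. So (2.3.1) embeds $H^3_Y(\mathscr X,\mathbb Z_p(1))$ in $\mathrm{Hom}(\mathrm{CH}_1(\mathscr X),\mathbb Z_p)$. By Proposition 3.2.1, its rank is at most $c+rq$. The localization sequence
$$0\to\mathbb Q_p^{c-1}\to H^2(\mathscr X)\to H^2(X)\to H^3_Y(\mathscr X)\to H^3(\mathscr X)\to M\to0$$
now yields
$$\dim M\ge(c-1)+(1+2rq+h^0)-(c+rq)+r(p_g-q)+\tau=rp_g+h^0+\tau .$$
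By Lemma 6.2.1, $M=W\supset\Xi_{\mathbb Q}$. This completes the proof of Lemma 5.2.1 and of Theorem 1.2.1. ∎

## 7. Proof of Theorem 1.3.1

### 7.1. Necessity of the Tate conjecture

One direction of (1) is Theorem 1.2.1. For the other, assume (L′) for all surfaces. By the structure of $B(X)^*$ found in §4.2, every character of finite order of $\mathrm{CH}_0(X)$ then comes from $\mathrm{Br}(X^{\rm an})$.

Let $Y$ be a smooth projective surface over $\mathbb F$, and let $\ell\ne p$. We may enlarge $\mathbb F$ so that it contains $\mu_\ell$. Let $\beta\in H^3(Y,\mu_\ell)$ be orthogonal to $\mathrm{Pic}(Y)$. It suffices to show that every such $\beta$ dies in $H^3(Y,\mu_{\ell^m})$ for some $m$. Indeed, duality and Nakayama's lemma then give $H^2(Y,\mathbb Z_\ell(1))=\mathrm{Pic}(Y)\otimes\mathbb Z_\ell$.

*Step 1: a local Brauer class.* Take $k$ unramified over $\mathbb Q_p$ with residue field $\mathbb F$. Lift a separable equation for $\mathbb F(Y)$ over $\mathbb F(t_1,t_2)$. This gives a smooth projective surface $X_0$ over $k$ and a divisorial valuation $v$, of ramification index one, with residue field $\mathbb F(Y)$. Choose a normal proper model on which $v$ defines a component $Y_0$ mapping to $Y$.

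We work on Berkovich spaces. The tube $]Z[$ of a closed subset $Z$ of the special fiber is open, and its $\mu_n$-cohomology is the cohomology of $Z$ with coefficients in the nearby cycles [Be, Theorem 3.1]. So $\beta$ gives a class on $]Y_0[$. It vanishes at $v$, because $H^3_{\rm ur}(Y,\mu_\ell^{\otimes2})=0$ [CTSS]. Choose a trivialization $s$ on an open neighborhood $\Omega\subset\,]Y_0[$ of $v$.

For every curve $\Gamma\subset Y_0$ we have $\beta|_\Gamma=0$, by the assumption on $\beta$. Choose a trivialization $s_\Gamma$ on $\Gamma$. Then $s-s_\Gamma$ is a class in $H^2(\Omega\cap\,]\Gamma[,\mu_\ell)$, and these open sets cover $\Omega-\{v\}$. On overlaps the classes differ by elements of $H^2(\Gamma\cap\Gamma',\mu_\ell)$. Such elements are Chern classes, so their germs vanish. We obtain a section $a$ over $\Omega-\{v\}$ of the sheaf associated with $U\mapsto H^2(U,\mu_\ell)$.

*Step 2: a global character.* Let $\Omega'\subset\Omega$ be a compact neighborhood of $v$. At a point $y$ of its boundary, $a$ is killed by a finite extension of the completed residue field. By weak approximation and Krasner's lemma, that extension is defined by a monic polynomial whose coefficients are rational functions regular at $y$, and which splits into distinct linear factors over the completion at $v$.

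By compactness, finitely many such polynomials suffice. Let $f:X\to X_0$ be a smooth projective model of their splitting field. Then $v$ splits completely, and $X$ is geometrically integral over $k$. The section $f^*a$ vanishes near the preimage of the boundary of $\Omega'$. So its restriction to $f^{-1}(\Omega'-\{v\})$ extends by zero to the complement of $f^{-1}(v)$. No curve meets $f^{-1}(v)$, so by Lemma 2.1.1(2) the extended section defines a character of $\mathrm{CH}_0(X)$.

By assumption, this character comes from $\mathrm{Br}(X^{\rm an})$. The map $f$ is a local isomorphism above $v$. So by Lemma 2.1.1(3), on a neighborhood $\Omega''$ of $v$, the values of $a$ at closed points are those of a class in $H^2(\Omega'',\mu_n)$, for some $n=\ell^m$. Pass to coefficients $\mu_n$ and subtract this class from $s$. Then $a$ vanishes at all closed points of $\Omega''$.

*Step 3: vanishing of $\beta$.* By [CoP] and [CJS], there is a higher regular model, whose reduced special fiber $\bigcup Y_j$ has simple normal crossings, such that the component $Y_1$ of $v$ satisfies $]Y_1[\,\subset\Omega''$. Let $i$ be the inclusion of the special fiber. The pair $(\beta,s)$ defines a class $\theta\in H^3(Y_1,Ri^!\mu_n)$ lifting $\beta$.

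At a closed point $y\in Y_1$, the class $\theta$ is an element of $\mathrm{Br}(\mathscr O_y^h[1/p])$ whose values are those of $a$. It vanishes by the local theorem recalled in §4.1. So $\theta$ has zero image in $H^0(Y_1,R^3i^!\mu_n)$, and it lies in
$$H^1(Y_1,R^2i^!\mu_n)=\bigoplus_jH^1(Y_1\cap Y_j,\mathbb Z/n).$$
There it splits at all closed points, so it is zero by the Chebotarev theorem. Thus $\beta$ vanishes in $H^3(Y_1,\mu_n)$. As $Y_1\to Y$ is birational, it vanishes in $H^3(Y,\mu_n)$. ∎

### 7.2. A counterexample in dimension three

Let $\pi$ be a uniformizer of $k$, and let $\psi$ be the unramified quadratic character. Let $Q$ be the conic of the quaternion algebra $(\psi,\pi)$. Consider the Tate curves $\mathsf E=\mathbb G_m/\pi^{\mathbb Z}$ and $\mathsf E'=\mathbb G_m/\pi^{2\mathbb Z}$, and put
$$Z=(\mathsf E\times \mathsf E')/\big((t,s)\sim(t^{-1},\pi s)\big),\qquad X=Z\times Q .$$

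The map $(\mathbb G_m^2)^{\rm an}\to Z^{\rm an}$ is a topological covering, since its deck group acts freely on the valuations of $(t,s)$. Deck transformations change the Brauer class $(\psi,t)$ by a multiple of $(\psi,\pi)$, which vanishes on $X$. So $(\psi,t)$ is a global section of $R^2\rho_*\mathbb G_m$ on $X^{\rm an}$. By Lemma 2.1.1(2), it defines a character $\chi:\mathrm{CH}_0(X)\to\mathbb Z/2$.

Let $j:S=\mathsf E\times Q\to X$ be given by $s=1$. The surface $S$ is suggested by the examples in [PS]. Put $L=k(\sqrt{-\pi})$, choose $y\in Q(L)$, and let
$$z=N_{L/k}\big([(\sqrt{-\pi},y)]-[(1,y)]\big)\in A_0(S).$$
Then $\chi(j_*z)=\mathrm{inv}_L(\psi,\sqrt{-\pi})=1/2$, so $j_*z$ is not divisible by $2$. On the other hand, $z$ maps to zero in $A_0(\mathsf E)=k^\times/\pi^{\mathbb Z}$, because $N_{L/k}\sqrt{-\pi}=\pi$. Since $S_L=\mathsf E_L\times\mathbb P^1$, it follows that $2z=0$.

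Let $\alpha\in\mathrm{Br}(X^{\rm an})$. The map $H^1(\overline Z,\mathbb Q_2)\to H^1(\overline{\mathsf E},\mathbb Q_2)$ is zero, hence so is $j^*$ on geometric $H^3$. As in §6.3, $j^*\delta\alpha$ therefore lies rationally in $H^1(k,H^2(\overline S,\mathbb Q_2(1)))$. This group injects into the cohomology of the two curves $\mathsf E\times y$ and $1\times Q$, on which $\alpha$ is torsion.

So $j^*\delta\alpha$ is torsion in $H^3(S,\mathbb Z_2(1))$, and it equals $\delta\alpha_0$ for some $\alpha_0\in\mathrm{Br}(S)$. As $S\to\mathsf E$ is a smooth conic bundle, $\alpha_0$ comes from $\mathrm{Br}(\mathsf E)$. Lemma 2.2.1 now gives
$$\langle j_*z,\alpha\rangle=\langle z,\alpha_0\rangle=0 .$$
Thus $j_*z$ lies in $\mathrm{Ker}(\Phi)$ and is not divisible. The same cycle works on $X\times\mathbb P^{d-3}$. This completes the proof of Theorem 1.3.1. ∎
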